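\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

\title[Lagrangian fibrations by Jacobians]{Recovering a K3 surface from a Lagrangian fibration by Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

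\begin{document}

\begin{abstract}
Sawon conjectured that a family of curves whose compactified relative Jacobian is a Lagrangian fibration of a hyperk\"ahler manifold must be a complete linear system on a K3 surface. We prove this in every genus. It follows from a statement which makes no reference to singular fibers: if an integral cohomology class of the total space turns the general fiber of a Lagrangian fibration into a principally polarized Jacobian, then the curves form such a linear system. The surface is found by rebuilding the evaluation map of the family from first-order data along its members. As an application, a hyperk\"ahler sixfold with a Lagrangian fibration and an integral class inducing principal polarizations on the smooth fibers is a deformation of the Hilbert cube of a K3 surface.
\end{abstract}

\maketitle

\noindent {\sc Keywords.} Lagrangian fibration, Beauville--Mukai system, theta divisor, K3 surfaces

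\noindent {\sc MSC2020 Classification.} 14J42, 14J28, 14H40, 14D06

\section{Introduction}

All varieties are complex, and a general point means a point of a dense Zariski open subset. A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $M$ whose holomorphic 2-forms are the multiples of a symplectic form $\sigma$. We write $q$ for its Beauville--Bogomolov form. When $\dim M=2g$, a \emph{Lagrangian fibration} is a surjective holomorphic map $\pi:M\to\BP^g$ with connected fibers $M_b$, the general one being Lagrangian. We assume $g\geq 2$ throughout.

Our problem is to prove a converse to the following construction of Mukai \cite{Mu} and Beauville \cite{Be}.

\begin{example}\label{e.BM}
Let $H$ be a base-point-free line bundle on a K3 surface $S$ with $H^2=2g-2$. The curves of $|H|\cong\BP^g$ have genus $g$, and their universal family is a double fibration
$$|H|\stackrel{\rho}{\longleftarrow}\sU\stackrel{\mu}{\longrightarrow}S.$$
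If all the curves are integral, the compactified relative Jacobian of $\rho$, in any degree, is a hyperk\"ahler manifold with a Lagrangian fibration over $|H|$. It is called a \emph{Beauville--Mukai system}. It is of \emph{$K3^{[g]}$ type}, that is, a deformation of the Hilbert scheme $S^{[g]}$.
\end{example}

The Jacobians depend on $\rho$ alone, and the surface seems to be forgotten. Sawon predicted that it is not (see \cite{Sa1}, \cite{Sa2} and the survey \cite{Sa3}).

\begin{conjecture}\label{c.Sawon}
Let $\sC\to\BP^g$ be a flat projective family of integral Gorenstein curves of genus $g$. If its compactified relative Jacobian, in some degree, is a Lagrangian fibration of a hyperk\"ahler manifold, then the curves form a complete linear system on a K3 surface.
\end{conjecture}

Markushevich \cite{Mar} settled the case $g=2$. Under mild assumptions on the singular curves, Sawon proved the conjecture when the discriminant hypersurface has degree greater than $4g+20$ in \cite{Sa1}. In \cite{Sa2} he proved it for non-hyperelliptic curves of genus $3$, $4$ or $5$, and in some further cases of genus $3$. To our knowledge, it was not known in any genus $g\geq6$ without an extra hypothesis. The approach of \cite{Sa1} follows Hurtubise \cite{Hur}: one looks for the surface as the leaf space of the null foliation of a 2-form on $\sC$. The obstacle is to show that the leaves are algebraic.

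We approach the conjecture through a statement about the general fiber, for which we need the following notion.

\begin{definition}\label{d.principal}
A \emph{principal class} for a Lagrangian fibration $\pi:M\to\BP^g$ is a class $m\in H^2(M,\Z)$ whose restriction to a smooth fiber is a principal polarization.
\end{definition}

\begin{theorem}\label{t.main}
Let $\pi:M\to\BP^g$ be a Lagrangian fibration with a principal class $m$. Assume that, for general $b$, the fiber $M_b$ polarized by $m$ is the Jacobian of a smooth curve $C_b$. Then there are a K3 surface $S$, a base-point-free line bundle $H$ on $S$ with $H^2=2g-2$, and an isomorphism $\BP^g\cong|H|$ with the following properties.
\begin{itemize}
\item[(i)] For general $b$, the curve $C_b$ is isomorphic to the corresponding member of $|H|$.
\item[(ii)] If $m$ has type $(1,1)$, then $M$ is birational over $|H|$ to the relative Picard variety $\Pic^{g-1}$ of the smooth members of $|H|$.
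\item[(iii)] Either $H$ is primitive and $M$ is of $K3^{[g]}$ type, or $g=5$, the class $H$ is divisible by $2$, and $M$ is a deformation of O'Grady's tenfold.
\end{itemize}
\end{theorem}

The existence of a principal class is not among the hypotheses of Conjecture \ref{c.Sawon}, but it can be arranged by changing the degree. This gives the conjecture in full.

\begin{theorem}\label{t.Sawon}
In the setting of Conjecture \ref{c.Sawon}, the family $\sC\to\BP^g$ is isomorphic to the universal curve of a complete linear system on a K3 surface $\bar S$ with at worst rational double points. If $\sC$ is nonsingular, so is $\bar S$.
\end{theorem}

Because Theorem \ref{t.main} asks nothing of the singular fibers, it can be applied to the classification of hyperk\"ahler manifolds. Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV} proved that a hyperk\"ahler fourfold with integral classes $l,m$ satisfying $\int l^4=0$ and $\int l^2m^2=2$ is of $K3^{[2]}$ type. In higher dimensions they computed the Riemann--Roch polynomial when there is a Lagrangian fibration with a principal class (Theorem \ref{t.DHMV} below). For sixfolds, we determine the deformation type.

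\begin{theorem}\label{t.six}
A hyperk\"ahler sixfold admitting a Lagrangian fibration with a principal class is of $K3^{[3]}$ type.
\end{theorem}

Both alternatives in Theorem \ref{t.main} (iii) occur. The assumption on Jacobians cannot be dropped from that theorem, as the fibrations by intermediate Jacobians of cubic threefolds in \cite{LSV} show. Apart from Theorem \ref{t.Sawon}, we make no claim about fibrations for which only a multiple of the principal polarization extends to $M$.

Our descent step parallels an argument in Hwang's work on families of embeddings. In the proof of Theorem 3.1 of \cite{Hw}, a family of submanifolds is viewed as a double fibration $(\rho,\mu)$. The distribution $\ker{\rm d}\mu$ is identified from first-order data along all the fibers of $\rho$, and the ambient space is then reached by descent along this distribution. Section 4 of \cite{Hw} applies this to curves on K3 surfaces. There the map $\mu$ is given and the issue is its uniqueness. Here we prove its existence. The first-order datum is the isomorphism $T_b\BP^g\cong H^0(C_b,K_{C_b})$ supplied by $\sigma$. It prescribes, for each $p\in C_b$, a hyperplane of $\BP^g$ which ought to consist of the curves passing through $p$.

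To integrate these hyperplanes, we show that the relative theta divisor is ruled by curves lying over lines of $\BP^g$. This rests on \cite{DHMV} and on the work of Druel \cite{Dr} and Markman \cite{Mk}. In dimension four, the same ruling is used in \cite{DHMV} to find the K3 surface. We then pass from the theta divisor to individual points of the curves by means of the Gauss map, the tool of Andreotti's proof of the Torelli theorem.

\bigskip
Section 2 constructs the theta divisor attached to a principal class, and Section 3 studies its ruling. Section 4 contains the descent theorem, which concerns families of curves only and can be read on its own. Theorems \ref{t.main} and \ref{t.Sawon} are proved in Section 5, and Theorem \ref{t.six} in Section 6.

\section{Principal classes and theta divisors}

Let $\pi:M\to B=\BP^g$ be a Lagrangian fibration. Put $L=\pi^*\sO(1)$ and $l=c_1(L)$. We use the following results, mostly due to Matsushita (see \cite{Ma16} and the survey \cite{HM}).

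\begin{theorem}\label{t.Mat}
\begin{itemize}
\item[(1)] Every fiber of $\pi$ has dimension $g$, the smooth fibers are abelian varieties, and $q(l)=0$.
\item[(2)] For a smooth fiber $M_b$, the kernel of $H^2(M,\Q)\to H^2(M_b,\Q)$ is the hyperplane $l^\perp$.
\item[(3)] The fibration extends, as a Lagrangian fibration over $\BP^g$, to every small deformation of $M$ on which $l$ remains of type $(1,1)$.
\end{itemize}
\end{theorem}

By (2), a principal class $m$ is congruent modulo $l^\perp$ to a positive multiple of a K\"ahler class. Hence $q(l,m)>0$. The next result is Theorem 3.1 of \cite{DHMV}, which builds on an argument of R\'ios Ortiz.

\begin{theorem}\label{t.DHMV}
If $m$ is a principal class, then $q(l,m)=1$, the form $q$ is even, and every line bundle $N$ on $M$ satisfies
$$\chi(M,N)=\binom{\frac12 q(N)+g+1}{g}.$$
\end{theorem}

The following lemma allows us to assume that $m$ has type $(1,1)$.

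\begin{lemma}\label{l.twist}
Let $m$ be a principal class. There is a hyperk\"ahler deformation of $M$ which has a Lagrangian fibration over $B$ with the same polarized smooth fibers, and on which $m$ has type $(1,1)$.
\end{lemma}

\begin{proof}
Let $\eta$ be a K\"ahler form on $B$ in the hyperplane class. For each $t\in\C$, the form $\sigma_t=\sigma+t\pi^*\eta$ is holomorphic symplectic for a unique complex structure on $M$. For this structure $\pi$ is still holomorphic and its fibers are unchanged \cite{Ve}. These complex structures are all K\"ahler \cite{SV}. Since $q(\sigma_t,m)=q(\sigma,m)+t\,q(l,m)$ and $q(l,m)\neq0$, some $t$ gives $q(\sigma_t,m)=0$.
\end{proof}

\begin{lemma}\label{l.theta}
Let $m$ be a principal class of type $(1,1)$. Then $M$ is projective, and there is a prime divisor $\Theta\subset M$ whose restriction $\Theta_b$ to the general fiber is a theta divisor of class $m|_{M_b}$. It satisfies
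$$q(\Theta,L)=1\quad\mbox{and}\quad q(\Theta)\leq-2.$$
\end{lemma}

\begin{proof}
We have $q(m+kl)>0$ for large $k$, so $M$ is projective by Huybrechts' criterion \cite{Huy}. The direct image of the line bundle of class $m$ has rank one. Hence $m+kl$ is the class of an effective divisor for large $k$. Let $\Theta$ be the part of this divisor that dominates $B$. By Theorem \ref{t.Mat} (2), each component of $\Theta$ restricts on the general fiber to a positive multiple of the primitive class $m|_{M_b}$. Therefore $\Theta$ is prime. Its class is principal, so $q(\Theta,L)=1$.

Since $h^0(M_b,\Theta_b)=1$, every member of $|\Theta+kL|$ contains $\Theta$. Thus
$$h^0(M,\Theta+kL)=h^0(M,kL)=\binom{k+g}{g}\quad\mbox{for }k\geq0.$$
For large $k$, the class of $N=\Theta+kL$ lies in the positive cone. A very general small deformation of the pair $(M,N)$ has Picard number one and is projective, so $N$ is ample on it. Kodaira vanishing and semicontinuity give $h^0(M,N)\geq\chi(M,N)$. By Theorem \ref{t.DHMV}, this reads
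$$\binom{k+g}{g}\geq\binom{k+\frac12q(\Theta)+1+g}{g}\quad\mbox{for large }k.$$
It follows that $q(\Theta)\leq-2$.
\end{proof}

\section{The ruling of the theta divisor}

In this section $M$ and $\Theta$ are as in Lemma \ref{l.theta}. We recall the structure of prime exceptional divisors, from \cite{Dr} and Section 3 of \cite{Mk}.

\begin{theorem}\label{t.DM}
Let $E$ be a prime divisor with $q(E)<0$ on a projective hyperk\"ahler manifold $M$. There are a projective hyperk\"ahler manifold $M'$ birational to $M$, and a birational morphism from $M'$ which contracts the strict transform $E'$ of $E$ onto a variety $\Sigma$ of dimension $\dim M-2$. The general fiber $\Gamma$ of $E'\to\Sigma$ is a smooth rational curve or a union of two such curves, and
$$\alpha\cdot\Gamma=-2\,\frac{q(\alpha,E)}{q(E)}\quad\mbox{for all }\alpha\in H^2(M',\Z)=H^2(M,\Z).$$
\end{theorem}

Here the birational map $M\dashrightarrow M'$ is an isomorphism in codimension one, and it identifies the two lattices $(H^2,q)$.

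\begin{definition}\label{d.Gauss}
Let $B^o\subset B$ be a dense Zariski open subset over which $\pi$ is smooth and $\Theta_b$ is a theta divisor. For $b\in B^o$ and $v\in T_bB$, contracting $\sigma$ with any lift of $v$ gives a 1-form $\omega_v$ on $M_b$. The map $v\mapsto\omega_v$ is an isomorphism
\begin{equation}\label{e.iso}
T_bB\cong H^0(M_b,\Omega^1_{M_b}).
\end{equation}
For a smooth point $x$ of $\Theta_b$, let $\gamma(x)\in\BP T_bB$ be the direction of the vectors $v$ for which $\omega_v$ is conormal to $\Theta_b$ at $x$. We call $\gamma:\Theta\dashrightarrow\BP T_B$ the \emph{Gauss map}. By its domain we mean the set of these points $x$.
\end{definition}

\begin{proposition}\label{p.lines}
Through a general point of $\Theta$ there passes a curve $R\subset\Theta$ which $\pi$ maps isomorphically onto a line $\ell\subset B$. Moreover $\gamma(x)=[T_{\pi(x)}\ell]$ for every $x\in R$ in the domain of $\gamma$.
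\end{proposition}

\begin{proof}
Apply Theorem \ref{t.DM} to $E=\Theta$, and let $L'$ be the line bundle on $M'$ corresponding to $L$. Lemma \ref{l.theta} gives
$$L'\cdot\Gamma=-2/q(\Theta)\leq1.$$
A proper closed subset of $\Theta'$ meets the general fiber $\Gamma$ in at most finitely many points. So each component $R'$ of $\Gamma$ has a strict transform $R\subset\Theta$ which meets $\pi^{-1}(B^o)$, and $R'$ is not contained in the base locus of $|L'|$. The rational curve $R$ is not contracted by $\pi$, because the fibers over $B^o$ are abelian varieties. Hence
$$1\leq L\cdot R\leq L'\cdot R'.$$
We conclude that $\Gamma$ is irreducible and $L\cdot R=1$. This is the first assertion.

On a resolution of $\Theta'$, the general fiber over $\Sigma$ is a smooth rational curve with trivial normal bundle. The cotangent bundle restricts on it to $\sO(-2)\oplus\sO^{\oplus(2g-2)}$. Contracting the pull-back of $\sigma$ with tangent vectors to this curve gives a section of $\sO(-4)\oplus\sO(-2)^{\oplus(2g-2)}$, which must vanish. Therefore $R$ is tangent to the kernel of $\sigma|_\Theta$.

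Let $x\in R$ be in the domain of $\gamma$, put $b=\pi(x)$, and let $\xi$ span $T_xR$. The covector $\sigma(\xi,\cdot)$ annihilates $T_x\Theta$. Its restriction to $T_xM_b$ is the value of $\omega_v$ for $v={\rm d}\pi(\xi)\neq0$. Thus $\gamma(x)=[v]$.
\end{proof}

\begin{corollary}\label{c.split}
Suppose that $\gamma$ is dominant. For a general line $\ell\subset B$, the sets $\gamma^{-1}([T_b\ell])$ form a trivial finite covering of a dense Zariski open subset of $\ell$.
\end{corollary}

\begin{proof}
Both $\Theta$ and $\BP T_B$ have dimension $2g-1$. So there is a dense Zariski open subset $O\subset\BP T_B$ such that $\gamma^{-1}(O)\to O$ is finite \'etale and Proposition \ref{p.lines} applies at every point of $\gamma^{-1}(O)$. Let $x$ be a point with $\gamma(x)=[T_b\ell]\in O$. The curve $R$ through $x$ lies over the line through $b$ in the direction $\gamma(x)$, which is $\ell$. By Proposition \ref{p.lines}, it is a section of our covering. As $x$ was arbitrary, the covering is trivial.
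\end{proof}

\section{Rebuilding the evaluation map}

We now set aside $M$ and isolate the data from which a surface can be recovered.

\begin{definition}\label{d.char}
Let $B^o$ be a dense Zariski open subset of $B=\BP^g$. Let $\rho:\sU\to B^o$ be a smooth projective family of connected curves $C_b$ of genus $g$, and let $\tau$ be a holomorphic 2-form on $\sU$. For $v\in T_bB$, let $\tau_v$ be the 1-form on $C_b$ obtained by contracting $\tau$ with any lift of $v$. We say that $\tau$ is \emph{characteristic} if
\begin{itemize}
\item[(1)] it extends holomorphically to a smooth projective compactification of $\sU$; and
\item[(2)] the map $v\mapsto\tau_v$ is an isomorphism $T_bB\to H^0(C_b,K_{C_b})$ for every $b\in B^o$.
\end{itemize}
In this case, for a line $\ell$ meeting $B^o$, we let $Z_\ell\subset\rho^{-1}(\ell\cap B^o)$ be the curve whose fiber over $b$ is the zero set of $\tau_v$, where $v$ spans $T_b\ell$.
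\end{definition}

\begin{example}
In Example \ref{e.BM}, the pull-back by $\mu$ of the symplectic form of $S$ is characteristic. The form $\tau_v$ is the normal vector field of the deformation $v$, under the isomorphism $N_{C_b/S}\cong K_{C_b}$. For a general pencil $\ell$, the curve $Z_\ell$ is the union of the $2g-2$ sections given by the base points.
\end{example}

The last property characterizes these examples.

\begin{theorem}\label{t.descent}
Let $\tau$ be a characteristic form on $\rho:\sU\to B^o$. Suppose that for a general line $\ell$, every irreducible component of $Z_\ell$ maps birationally to $\ell$. Then there are a K3 surface $S$, a base-point-free line bundle $H$ with $H^2=2g-2$, and an isomorphism $B\cong|H|$, such that $\sU$ is birational over $B$ to the universal curve of $|H|$.
\end{theorem}

\begin{proof}
Let $B^*$ be the dual projective space. For $b\in B$, let $b^\perp\subset B^*$ be the set of hyperplanes through $b$. For $p\in C_b$, let $\psi(p)\in b^\perp$ be the hyperplane whose tangent space at $b$ is $\{v\mid\tau_v(p)=0\}$. This defines a morphism
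$$\psi:\sU\to B^*.$$
By Definition \ref{d.char} (2), its restriction $C_b\to b^\perp$ is the canonical map of $C_b$.

Choose a smooth projective compactification $\overline{\sU}$ on which $\rho$ is a morphism. Let $\mu:\overline{\sU}\dashrightarrow S$ be its maximal rationally connected fibration, with $S$ smooth and projective (Section IV.5 of \cite{Ko}). The general fiber of $\mu$ is a rationally connected projective manifold, and a very general fiber contains every rational curve that meets it. Since the fibers carry no nonzero holomorphic forms of positive degree, $\tau$ is the pull-back of a nonzero holomorphic 2-form on $S$. In particular $\dim S\geq2$.

\medskip\noindent\emph{Step 1: $S$ is a surface, and $\psi$ descends to $S$.}
The pairs $(p,\ell)$, where $\ell$ is a line with $\rho(p)\in\ell\subset\psi(p)$, form a $\BP^{g-2}$-bundle over $\sU$. This irreducible variety dominates the Grassmannian of lines, and each such pair satisfies $p\in Z_\ell$. Take a very general point $p$ and a general such line $\ell$. By hypothesis, $p$ lies on a rational curve which dominates $\ell$. This curve is contained in the fiber $F$ of $\mu$ through $p$.

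Letting $\ell$ vary, we see that $\rho(F)$ contains the hyperplane $\psi(p)$. Hence $\dim F\geq g-1$. Since $\dim\sU=g+1$ and $\dim S\geq2$, we obtain
$$\dim S=2\quad\mbox{and}\quad\rho(F)=\psi(p).$$
Thus $\psi$ is constant on the general fiber of $\mu$, and $\psi=\phi\circ\mu$ for a rational map $\phi:S\dashrightarrow B^*$. After blowing up $S$, we may assume that $\phi$ is a morphism. Put $H=\phi^*\sO(1)$.

\medskip\noindent\emph{Step 2: the curves $C_b$ are members of $|H|$.}
The image $\phi(S)$ contains the curves $\psi(C_b)$, which span the distinct hyperplanes $b^\perp$. So $\phi(S)$ is a surface which spans $B^*$. The divisors $S_b=\phi^*(b^\perp)$ form a base-point-free linear subsystem of $|H|$ of dimension $g$. By Bertini's theorem, its general member is smooth and connected.

For general $b$, the canonical map of $C_b$ factors through the map $\mu:C_b\to S_b$. A canonical map is either an embedding or a double cover of a smooth rational curve. Hence either $C_b\to S_b$ is an isomorphism or $S_b$ is rational. The second case is impossible, because $S$ has a nonzero 2-form and so is not uniruled. Therefore $(\mu,\rho)$ maps $\sU$ birationally onto the total space of the curves $S_b$, and $H|_{S_b}\cong K_{S_b}$. By adjunction,
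$$H^2=2g-2\quad\mbox{and}\quad K_S\cdot H=0.$$

\medskip\noindent\emph{Step 3: $S$ may be taken to be a K3 surface.}
Let $S\to S_0$ be the minimal model. Then $K_S$ is the sum of the pull-back of $K_{S_0}$, which is effective and nef, and an effective divisor containing all the exceptional curves. Since $H$ is nef and $K_S\cdot H=0$, each of these summands is orthogonal to $H$. So $\phi$ factors through $S_0$, and we may replace $S$ by $S_0$.

As $K_S^2\geq0$ and $H^2>0$, the Hodge index theorem shows that $K_S$ is numerically trivial. Being effective, it is trivial. Thus $S$ is a K3 surface or an abelian surface. The line bundle $H$ is nef and big, so
$$g+1\leq h^0(S,H)=\chi(\sO_S)+g-1.$$
This forces $\chi(\sO_S)=2$. Hence $S$ is a K3 surface and the curves $S_b$ fill up $|H|$.
\end{proof}

\section{Proof of Theorems \ref{t.main} and \ref{t.Sawon}}

In Lemmas \ref{l.curves} and \ref{l.points}, we keep the hypotheses of Theorem \ref{t.main} and assume that $m$ has type $(1,1)$. We shrink $B^o$ whenever convenient.

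For a curve $C$ of genus $g$, let $W\subset\Pic^{g-1}(C)$ be the divisor of effective classes. Let $\iota$ be the involution $N\mapsto K_C\otimes N^{-1}$ of $\Pic^{g-1}(C)$. A family of Jacobians need not be the Jacobian of a family of curves. The discrepancy is described by the following form of the Torelli theorem, due to Serre \cite{Se}.

\begin{lemma}\label{l.curves}
There are a smooth projective family of curves $\rho:\sU\to B^o$ and a character $\epsilon:\pi_1(B^o)\to\Z/2$ with the following properties. Over the \'etale cover of $B^o$ defined by $\epsilon$, there is an algebraic isomorphism $j$ from $\Pic^{g-1}(\sU/B^o)$ to $M$ which sends $W$ to $\Theta$. The continuation of $j$ along a loop $\alpha$ is $j\circ\iota^{\epsilon(\alpha)}$. If the curves are hyperelliptic, then $\epsilon=0$.
\end{lemma}

\begin{proof}
Over an algebraic closure of $\C(B)$, the generic fiber of $(M,\Theta)$ is isomorphic to $(\Pic^{g-1}(C),W)$ for some curve $C$. Isomorphisms between two such pairs correspond bijectively to isomorphisms of the polarized Jacobians, with $\iota$ corresponding to $-1$. By the Torelli theorem, each of them is uniquely of the form $f_*\circ\iota^e$, where $f$ is an isomorphism of curves and $e\in\Z/2$. In the hyperelliptic case we require $e=0$ here.

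The Galois descent datum of $(M,\Theta)$ therefore gives a descent datum for $C$ and a quadratic character. The former is effective since $K_C$ is ample. Spreading out over an open subset of $B$ proves the lemma.
\end{proof}

As $\iota$ acts on 1-forms by $-1$, the isomorphism (\ref{e.iso}) gives a well-defined identification $\BP T_bB=|K_{C_b}|$. We recall the Gauss map of $W$ (Section VI.3 of \cite{ACGH}). The smooth points of $W$ are the classes of effective divisors $D$ with $h^0(D)=1$, and the Gauss map sends $D$ to the unique canonical divisor containing it. A general canonical divisor $Z$ consists of $2g-2$ distinct points. The Gauss fiber over $Z$ consists of the following subsets $D\subset Z$, which we call \emph{admissible}.
\begin{itemize}
\item If $C$ is not hyperelliptic, these are all subsets with $g-1$ elements.
\item If $C$ is hyperelliptic, then $Z$ is a union of $g-1$ conjugate pairs, and these are the subsets containing exactly one point of each pair.
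\end{itemize}
In particular $\gamma$ is dominant. The involution $\iota$ sends $D$ to $Z\setminus D$.

\begin{lemma}\label{l.points}
The character $\epsilon$ is trivial. For a general line $\ell$, the canonical divisors $Z_b\subset C_b$ corresponding to $[T_b\ell]$ form a trivial covering of a dense Zariski open subset of $\ell$.
\end{lemma}

\begin{proof}
Let $\ell^o\subset\ell\cap B^o$ be a dense Zariski open subset over which Corollary \ref{c.split} holds and $Z_b$ is general in the above sense. A loop $\alpha$ in $\ell^o$ based at $b$ induces a permutation $\alpha_*$ of $Z_b$. Its monodromy on the Gauss fiber is
$$D\mapsto\alpha_*D\ \mbox{ if }\epsilon(\alpha)=0,\qquad D\mapsto Z_b\setminus\alpha_*D\ \mbox{ if }\epsilon(\alpha)=1.$$
By Corollary \ref{c.split}, this monodromy fixes every admissible $D$.

Suppose that $\epsilon(\alpha)=1$. Then $C_b$ is not hyperelliptic, so $g-1\geq2$. For any $p\in Z_b$, some admissible $D$ contains both $p$ and $\alpha_*p$. The point $\alpha_*p$ belongs to $D$ but not to $Z_b\setminus\alpha_*D$, a contradiction. Hence $\epsilon(\alpha)=0$. Since $\pi_1(\ell^o)\to\pi_1(B^o)$ is surjective for a general line, $\epsilon$ is trivial.

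Now $\alpha_*$ preserves every admissible subset. Each point of $Z_b$ is the intersection of the admissible subsets containing it. So $\alpha_*$ is the identity.
\end{proof}

To identify the deformation type, we use the known structure of moduli spaces of sheaves on K3 surfaces. Part (1) below is from \cite{Yo}, part (2) from \cite{PR}, and the irreducibility and part (3) from \cite{KLS}.

\begin{theorem}\label{t.moduli}
Let $v_0=(0,H_0,a)$ be a primitive Mukai vector on a projective K3 surface, with $H_0$ effective, $H_0^2\geq2$ and $a\neq0$. Let $M_v$ be the moduli space of semistable sheaves with Mukai vector $v=dv_0$, for a $v$-generic polarization. It is irreducible of dimension $2n=v^2+2$.
\begin{itemize}
\item[(1)] If $d=1$, it is a hyperk\"ahler manifold of $K3^{[n]}$ type.
\item[(2)] If $d=2$ and $H_0^2=2$, it has a hyperk\"ahler resolution which is a deformation of O'Grady's tenfold.
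\item[(3)] In all other cases it is singular and locally factorial, with terminal symplectic singularities.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Lemma \ref{l.twist}, we may assume that $m$ has type $(1,1)$. By Lemmas \ref{l.curves} and \ref{l.points}, we can identify $\pi^{-1}(B^o)$ with $\Pic^{g-1}(\sU/B^o)$. Let $\tau$ be the pull-back of $\sigma$ by the morphism
$$\sU\to M,\qquad p\mapsto\sO_{C_{\rho(p)}}((g-1)p).$$
This morphism is algebraic and $M$ is projective, so $\tau$ extends to any smooth compactification of $\sU$. On each curve, the morphism is $g-1$ times an Abel--Jacobi map, up to a translation. Thus $\tau_v=(g-1)\omega_v$ under the usual identification of 1-forms, and $\tau$ is characteristic by (\ref{e.iso}). Lemma \ref{l.points} is the remaining hypothesis of Theorem \ref{t.descent}, which gives (i) and (ii).

Write $H=dH_0$ with $H_0$ primitive. Tensoring with the canonical bundles of the curves identifies $\Pic^{g-1}$ with $\Pic^{3g-3}$. So $M$ is birational to $M_v$ for
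$$v=(0,H,2g-2)=d\,(0,H_0,dH_0^2).$$
A $\Q$-factorial terminal projective symplectic variety which is birational to a hyperk\"ahler manifold is smooth \cite{Na}. This rules out case (3) of Theorem \ref{t.moduli}. In case (2) we have $2g-2=8$, so $g=5$. Birational hyperk\"ahler manifolds are deformation equivalent \cite{Huy}, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Sawon}]
Write $\rho:\sC\to B$ for the family and $\omega$ for its relative dualizing sheaf. Let $X^e\to B$ be the compactified relative Jacobian of degree $e$, which is projective \cite{AK}. Suppose that $X^d$ is hyperk\"ahler and Lagrangian over $B$. Its general fiber is an abelian variety, so the general curve is smooth.

We first show that $X^{g-1}$ is hyperk\"ahler as well. Put $e=g-1-d$. The group scheme $\Pic^0(\sC/B)$ is smooth with connected fibers. Hence the $(2g-2)$-th power map $\Pic^e\to\Pic^{(2g-2)e}$ is \'etale and surjective. So we can cover $B$ by Euclidean open sets $U_i$ over which there are sections $N_i$ of $\Pic^e$ with $N_i^{2g-2}=\omega^e$. Tensoring with $N_i$ identifies $X^d$ with $X^{g-1}$ over $U_i$. Two such identifications differ by translation by a torsion section of $\Pic^0$.

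These translations preserve $\sigma$. It suffices to check this near a smooth fiber. There, a translation is the time-one flow of a vertical vector field whose contraction with $\sigma$ is the pull-back of a 1-form $a$ on the base. By Cartan's formula, the translation adds the pull-back of ${\rm d}a$ to $\sigma$. If it has finite order, then ${\rm d}a=0$.

Consequently $M=X^{g-1}$ is a smooth projective symplectic variety, Lagrangian over $B$. Matsushita's theorem \cite{Ma05} gives $R^i\pi_*\sO_M\cong\Omega^i_B$. By the Leray spectral sequence, $h^1(\sO_M)=0$ and $h^2(\sO_M)=1$. A compact K\"ahler symplectic manifold with these invariants is simply connected \cite{Sch}, so $M$ is hyperk\"ahler. The closure of $W$ in $M$ defines a principal class of type $(1,1)$. The proof of Theorem \ref{t.main} now applies with $\sU=\rho^{-1}(B^o)$. It shows that $\sC$ is birational over $B$ to the universal curve of a linear system $|H|$ on a K3 surface $S$.

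It remains to extend this birational map to an isomorphism. The open subset $\Pic^{g-1}\subset M$ is smooth and surjective over $B$, with Lagrangian fibers. Its vertical tangent bundle is the pull-back of $(\rho_*\omega)^*$. Hence (\ref{e.iso}) extends to an isomorphism $T_B\cong\rho_*\omega$ on all of $B$. The dualizing sheaf of an integral Gorenstein curve of genus $g\geq2$ is ample and globally generated \cite{Ha}. So the map $(\psi,\rho)$ in the proof of Theorem \ref{t.descent} extends to a finite morphism from $\sC$ onto
$$Y=\{(y,b)\in\phi(S)\times B\mid y\in b^\perp\}.$$
The variety $\sC$ is Cohen--Macaulay. It is smooth in codimension one, since the fibers are reduced and the general one is smooth. Thus $\sC$ is the normalization of $Y$ in the field $\C(\sC)$.

Let $S\to\bar S\to\phi(S)$ be the Stein factorization of $\phi$. Its first map contracts the $(-2)$-curves orthogonal to $H$, so $\bar S$ has at worst rational double points. The universal curve of $|H|$ on $\bar S$ is a $\BP^{g-1}$-bundle over $\bar S$. It is normal and finite over $Y$, and has function field $\C(\sC)$. Therefore it is isomorphic to $\sC$ over $B$. It is nonsingular only if $\bar S$ is.
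\end{proof}

\section{Proof of Theorem \ref{t.six}}

An indecomposable principally polarized abelian threefold is the Jacobian of a smooth curve \cite{OU}. So our task is to avoid decomposable fibers. They do occur, on Hilbert schemes of elliptic K3 surfaces, but the next proposition shows that they disappear under deformation.

\begin{proposition}\label{p.product}
Let $m$ be a principal class of type $(1,1)$ for $\pi:M\to B=\BP^g$. If the general fiber is a product of elliptic curves as a principally polarized abelian variety, then $M$ has Picard number at least $3$.
\end{proposition}

\begin{proof}
Put $K=\C(B)$. Over $\overline K$, the generic fiber of $\Theta$ has $g$ components, one for each elliptic factor. They meet in a single point, which is $K$-rational, and we take it as the origin of the generic fiber $M_K$. Since $\Theta$ is prime, the Galois group permutes the factors transitively. So $M_K$ is the Weil restriction of an elliptic curve over an extension $K'/K$ of degree $g$. As $B$ is simply connected, $K'/K$ is ramified along some prime divisor $D\subset B$. We claim that $\pi^{-1}(D)$ is reducible.

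Let $\ell$ be a general line and let $y\in\ell\cap D$. Choose a small \'etale neighborhood $T$ of $y$ in $\ell$, with a local parameter $u$, such that the cover induced by $K'$ has a component $T_1$ given by $w^e=u$ with $e\geq2$. By Bertini's theorem and adjunction, we may assume that $X=M\times_BT$ is smooth and has a nowhere vanishing volume form $\Omega$. The multiplicities of the components of the fiber $X_y$ are those of the components of $\pi^*D$. The origin extends to a section of $X\to T$, so $X_y$ has a component of multiplicity one. We shall find a component of multiplicity two.

The generic fiber of $X$ is the product of an abelian variety and the Weil restriction of an elliptic curve over $\C(T_1)$. Let $\sN'$ over $T$ and $\sE$ over $T_1$ be the N\'eron models of this abelian variety and this elliptic curve. The N\'eron model of the generic fiber is $\sN=\sN'\times\Res_{T_1/T}\sE$ (Section 7.6 of \cite{BLR}). Let $\sE^\zeta$ be the conjugate of $\sE$ under $w\mapsto\zeta w$, and consider the smooth group scheme
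$$\sN^\sharp=\sN'_{T_1}\times\prod_{\zeta^e=1}\sE^\zeta$$
over $T_1$. The natural morphism $\sN_{T_1}\to\sN^\sharp$ is an isomorphism on generic fibers. On the Lie algebras of the second factors, it is given by the matrix $((\zeta w)^i)$, where $\zeta^e=1$ and $0\leq i<e$. The determinant of this matrix vanishes to order $e(e-1)/2$.

Let $\nu$ and $\nu^\sharp$ generate the invariant relative volume forms of $\sN$ and $\sN^\sharp$. Up to units, we then have $\nu^\sharp=w^{e(e-1)/2}\nu$. The smooth locus of $X\to T$ meets $X_y$ and maps to $\sN$. Hence $\nu\wedge{\rm d}u=u^k\Omega$ up to a unit, for some $k\geq0$. The pull-back of $\Omega$ by the rational map $\sN^\sharp\dashrightarrow X$ is therefore a unit times
$$w^c\,\nu^\sharp\wedge{\rm d}w,\qquad c=(e-1)-\frac{e(e-1)}{2}-ek.$$
Since $X$ is proper over $T$, this rational map is defined at the generic points of the divisor $\{w=0\}$. So $c\geq0$, which forces $e=2$ and $k=c=0$. Thus the map is \'etale at these points. It sends them to generic points of components of $X_y$, along which $u=w^2$ vanishes to order two. The claim follows.

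Let $F$ be a component of $\pi^{-1}(D)$. If the Picard number were $2$, the class of $F$ would be a rational combination of $l$ and $m$. It restricts trivially to the general fiber, so it would be a multiple of $l$. Then a multiple of $F$ would be a member of $|nL|$ for some $n>0$, hence the pull-back of a divisor on $B$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.six}]
By Lemma \ref{l.twist}, we may assume that the principal class $m$ has type $(1,1)$. By the local Torelli theorem, a very general small deformation of $M$ on which $l$ and $m$ remain of type $(1,1)$ has Picard number $2$. By Theorem \ref{t.Mat} (3), it has a Lagrangian fibration for which $m$ is principal. So we may assume that $M$ has Picard number $2$.

The indecomposable factors of the geometric generic fiber correspond to the components of its theta divisor. Since $\Theta$ is prime, they are Galois conjugate, and so have equal dimensions. As $g=3$, the generic fiber is either indecomposable or a product of three elliptic curves. Proposition \ref{p.product} excludes the second case. Hence the general fiber is the Jacobian of a smooth curve, and $M$ is of $K3^{[3]}$ type by Theorem \ref{t.main} (iii).
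\end{proof}

\end{document}
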